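\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}

\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\curl}{curl}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ep}{\varepsilon}
\newcommand{\cT}{\mathcal T}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\sD}{\mathsf D}
\newcommand{\sZ}{\mathsf Z}
\newcommand{\sG}{\mathsf G}
\newcommand{\sV}{\mathsf V}
\newcommand{\fd}{\mathfrak d}
\newcommand{\bk}{\mathbf k}
\newcommand{\step}[2]{\smallskip\noindent\textbf{\underline{Step #1:} #2.}}

\begin{document}

\title[Blow-up at the Type I rate up to logarithms]{Blow-up for the forced Navier--Stokes equations at the Type I rate up to logarithms}
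\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textbf{Abstract} We study how close to scale invariance a singularity of the three-dimensional Navier--Stokes equations can come. First, we construct a solution which starts from rest, is driven by a smooth compactly supported force, becomes singular at $(0,T^*)$, and satisfies
$$|u(x,t)|\le C\,\frac{\log^\beta(2+1/d)}{d},\qquad d=|x|+\sqrt{T^*-t}.$$
Its $L^3$ norm thus grows only like a power of $\log\frac1{T^*-t}$. The smoothly forced singularities known so far, which go back to OpenAI, exceed the Type I rate by a power of $T^*-t$. Second, we construct singular solutions satisfying the Type I bound $|u|\le N/d$ itself, with a force bounded by $e^{-N^c}/d^3$.

\section{Introduction}

We consider the system
\begin{equation}\label{e.ns}
\NS(u,p):=\partial_tu+u\cdot\nabla u-\Delta u+\nabla p=f,\qquad\nabla\cdot u=0,\qquad x\in\R^3.
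\end{equation}
A point $(0,T^*)$ is \emph{singular} if $u$ is unbounded in each of its backward parabolic neighbourhoods. Put $d=|x|+\sqrt{T^*-t}$. The model for a singularity which respects the scaling of \eqref{e.ns} is the Type I bound
\begin{equation}\label{e.typeI}
|u(x,t)|\le N/d.
\end{equation}
For $f=0$ such a singularity can be neither self-similar \cite{NRS,Tsai} nor axisymmetric \cite{CSTY,KNSS}. Barker and Prange showed that under a Type I bound the $L^3$ norm concentrates on balls of radius $O(\sqrt{T^*-t})$ about the singular point \cite{BP20}, and that its cube grows at least like $\log\frac1{T^*-t}$ \cite{BP21}. With no Type I bound, the $L^3$ norm is unbounded \cite{ESS} and exceeds a power of an iterated logarithm along a sequence of times \cite{Tao,LM}. See \cite{BPop} for estimates of this kind with a force.

In September 2026, OpenAI \cite{OAI} constructed singular solutions with $f\in C_c^\infty$. They satisfy $\|u(t)\|_{L^\infty}\ge c(T^*-t)^{-(1+\delta)/2}$ for a fixed $\delta>0$, so they are supercritical by a power. This leaves a wide gap between the examples and the regularity theory.
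\begin{itemize}
\item[] \textbf{(Q)} How close to the Type I rate can a singularity be? Can critical norms really blow up as slowly as a power of a logarithm?
\end{itemize}
Our main result answers \textbf{(Q)} for smooth forces, up to the power of the logarithm.

\begin{theorem}\label{t.log}
There exist $\beta,C\in(0,\infty)$, a force $f\in C_c^\infty(\R^3\times(0,\infty))$ and a smooth solution $(u,p)$ of \eqref{e.ns} on $\R^3\times[0,1)$, supported in a fixed ball and with $u(\cdot,0)=0$, such that $(0,1)$ is a singular point and
\begin{equation}\label{e.main}
|u(x,t)|\le C\,\frac{\log^\beta(2+1/d)}{d},\qquad d=|x|+\sqrt{1-t}.
\end{equation}
Moreover $u\in L^\infty_tL^2_x\cap L^2_t\dot H^1_x$, and for $t$ close to $1$,
\begin{equation}\label{e.L3}
C^{-1}\log\frac1{1-t}\le\int_{\R^3}|u(x,t)|^3dx\le C\Big(\log\frac1{1-t}\Big)^{3\beta+1}.
\end{equation}
Finally,
\begin{equation}\label{e.orlicz}
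\sup_{0<t<1}\int_{\R^3}\frac{|u(x,t)|^3}{\log^{3\beta+2}(e+|u(x,t)|)}\,dx<\infty.
\end{equation}
\end{theorem}

By \eqref{e.main}, this one solution belongs to every supercritical space $L^a_tL^b_x$, that is, whenever $\frac2a+\frac3b>1$. For smooth forces, \eqref{e.orlicz} shows that the Escauriaza--Seregin--\v{S}ver\'ak criterion fails once it is weakened by a large power of the logarithm. It survives a weakening by an iterated logarithm \cite{BPmild,BPop}. By \eqref{e.L3}, any quantitative version of that criterion which allows smooth forces must lose at least $\exp(A^c)$, where $A$ bounds the $L^\infty_tL^3_x$ norm.

\subsection{Relation of Theorem \ref{t.log} to earlier work}

The closest work is \cite{OAI}, together with its exposition and simplification by Lei and Ren \cite{LR1,LR2,LR3} and its refinement to Gevrey forces \cite{Gev}. All of these have a power rate. We use none of their theorems, but the architecture of our proof is theirs. An axisymmetric vortex solves \eqref{e.ns} up to a stress supported in an annulus. The stress is supplied by short waves, which the shear amplifies from negligible size and the viscosity then destroys. We also follow \cite{OAI} in the similarity coordinates, the analytic core, the design of the inner profile, the fast modulation of the shear, the cone condition, the use of an auxiliary periodic variable, and the moment corrections. The underlying short-wave instability goes back to \cite{LS,LH,FV}.

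Two obstacles prevent one from letting $\delta\to0$ in that construction.

The first is the exterior flow, which in \cite{OAI} is a pure swirl. The axial momentum flux $\int(u_z^2-\frac12u_\theta^2)\,r\,dr$ has to be independent of $z$. For the scale-invariant swirl $u_\theta\sim1/r$ it contains the logarithm of the core radius, which depends on $z$. We use a \emph{helical} exterior with $u_z=u_\theta/\sqrt2$ at the singular time, so that the logarithm cancels. We then construct an exactly scale-invariant profile which connects to it. The Reynolds number $M$ becomes a free parameter, and it may be any large, slowly varying function of the scale.

The second is the accuracy. When $M$ is logarithmic in the scale, an error $O(M^{-n})$ for every $n$ does not give even a bounded force. We write all the corrections as one fixed point problem, which is contractive in spaces of jets with constants independent of the order. Iterating $M^c$ times leaves an error $\exp(-M^c)$.

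\subsection{Type I singularities}

Taking $M$ constant gives our second result.

\begin{theorem}\label{t.typeI}
There exist $c,N_0>0$ such that for every $N\ge N_0$ there is a smooth solution $(u,p,f)$ of \eqref{e.ns} on $\R^3\times(-\infty,0)$, singular at $(0,0)$, with
$$|u(x,t)|\le\frac{N}{|x|+\sqrt{-t}},\qquad|f(x,t)|\le\frac{e^{-N^c}}{(|x|+\sqrt{-t})^3}.$$
\end{theorem}

This solution is bounded in $L^\infty_tL^{3,\infty}_x$ and satisfies the Morrey-type bound assumed in \cite{BP20}. Hence no argument excluding \eqref{e.typeI} can tolerate a scale-invariant error of size $e^{-N^c}$ in the equation.

\subsection{Strategy of the proofs}

Both theorems follow from Theorem \ref{t.general} below, which treats a general $M$. Its proof has two parts. We first build an axisymmetric flow of radius $\sqrt q$, length $M\sqrt q$ and speed $M/\sqrt q$, where $q\simeq T^*-t+z^2/M^2$. Its residual is the radial divergence of a stress $T$. The work lies in making the shear unstable and placing $T$ in the cone of stresses which growing waves can produce. We then add waves of relative frequency $M^{1/2}$ and relative amplitude $M^{-1/2}$ whose Reynolds stress cancels $T$.

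\subsection{Concluding remarks}

We do not obtain a singularity with $f=0$. Theorem \ref{t.log} with $\beta=0$ would be a result of that depth: the force disappears in a blow-up limit, which would leave an unforced Type I singularity. We make no attempt to optimize $\beta$. We also do not decide whether the Type I hypothesis can be removed from the concentration theorem of \cite{BP20}.

\subsection*{Outline of the paper}

Section \ref{s.back} constructs the axisymmetric flow and Section \ref{s.waves} cancels its stress. Theorems \ref{t.log} and \ref{t.typeI} are proved in Section \ref{s.proof}. Appendix \ref{s.app} contains the two exact solutions that we glue, and two general lemmas. The constants $c,C$ never depend on $M$.

\section{A scale-invariant vortex with admissible stress}\label{s.back}

\subsection{Similarity variables and the stress}

In Sections \ref{s.back} and \ref{s.waves} the singular time is $t=0$. We put $\tau=-t\ge0$, use cylindrical coordinates $(r,\theta,z)$, and set $y=r^2/2$.

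\begin{definition}
Let $0<h_0<\frac1{10}$. A function $M(\ell)$ is \emph{$h_0$-admissible} if it is holomorphic for $|\operatorname{Im}\ell|<1$, positive on $\R$, and satisfies $|M'/M|\le h_0$ and $|M|\ge1/h_0$ in the strip. We write $M_*(s)=M(\log(1/s))$.
\end{definition}

For $(z,\tau)\neq(0,0)$ define $q>0$ and $\eta\in[-1,1]$, and then $\ell,Y,R$, by
$$\tau=q(1-\eta^2),\quad z=M\sqrt q\,\eta,\quad M=M_*(q),\qquad\ell=\log(1/q),\quad Y=y/q,\quad R=\sqrt{2Y}.$$
These are smooth coordinates up to $\tau=0$. We set $q=0$ when $z=\tau=0$. With $h=M'/M$ and $L=1-2h\eta^2$,
\begin{equation}\label{e.der}
q\partial_t=L^{-1}\big(\partial_\ell+Y\partial_Y+(\tfrac12-h)\eta\partial_\eta\big),\qquad M\sqrt q\,\partial_z=L^{-1}\big((1-\eta^2)\partial_\eta-2\eta(\partial_\ell+Y\partial_Y)\big).
\end{equation}
A function of $(Y,\eta,\ell)$ is called \emph{regular} if $|\partial^\alpha F|\le C^{|\alpha|+1}(\alpha!)^C$ for all $\alpha$. This Gevrey property is preserved by products, composition and integration. All cut-off functions are regular. We fix a regular nondecreasing $\iota$ with $\iota=0$ on $(-\infty,0]$, $\iota=1$ on $[1,\infty)$, and $\iota'(s)=e^{-1/s}$ for small $s>0$.

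For an axisymmetric divergence-free field $U$ write
$$rU_\theta=\Gamma=2y\Omega,\qquad U_z=w=\psi_y,\qquad rU_r=-\psi_z,\qquad g=(g_\theta,g_z)=(r\Omega_r,w_r).$$
We call $g$ the shear. Let $E=r^{-1}(\partial_t+U\cdot\nabla-\Delta+r^{-2})U_r$. The \emph{primitives} of $U$ are $\psi$ and functions $I,J,P,\Sigma$ with
\begin{equation}\label{e.prim}
I_y=\Gamma,\qquad J_y=w\Gamma,\qquad P_y=\Omega^2-E,\qquad\Sigma_y=w^2-yP_y.
\end{equation}
Define the stress $T=(T_\theta,T_z)$ by
\begin{equation}\label{e.stress}
\begin{split}
r^2T_\theta&=I_t+J_z-\psi_z\Gamma-I_{zz}-r^2g_\theta,\\
rT_z&=\psi_t+\Sigma_z-\psi_zw+yP_z-\psi_{zz}-rg_z.
\end{split}
\end{equation}
Differentiating \eqref{e.stress} in $y$ gives
\begin{equation}\label{e.res}
\NS(U,P)=r^{-2}\partial_r(r^2T_\theta)\,e_\theta+r^{-1}\partial_r(rT_z)\,e_z.
\end{equation}
The \emph{profiles} $G,W,\Psi$ are defined by $\Gamma=MG$, $w=Mq^{-1/2}W$ and $\psi=Mq^{1/2}\Psi$. We measure $\Omega,g,T$ in units of $M/q$, and $I,J,P,\Sigma$ in units of $Mq$, $M^2q^{1/2}$, $M^2/q$, $M^2$. Their profiles keep the same letters.

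Put $\fd=|g|^2+2\Omega g_\theta$. The two conditions needed by the waves are
\begin{align}
\fd&>0,\tag{U}\label{U}\\
T\cdot g&>|T|\sqrt{\fd_+}.\tag{C}\label{C}
\end{align}
When $\Omega>0$, \eqref{C} forces $g_\theta<0$. The goal of this section is the following statement.

\begin{proposition}\label{p.back}
There are $0<Y_0<Y_1<Y_2<Y_3$ and $\kappa>0$ such that, if $h_0$ is small and $M$ is $h_0$-admissible, there is an axisymmetric pair $(U,P)$, smooth on $(\R^3\times(-\infty,0])\setminus\{0\}$, which satisfies \eqref{e.res} and the following.
\begin{enumerate}
\item[(i)] $|U|\le CM_*(q+y)/\sqrt{q+y}$ everywhere, and $rU_\theta\ge cM_*(y)$ for $y\ge Y_2q$.
\item[(ii)] $T=0$ unless $Y_1<Y<Y_2$. There $c\zeta\le|T|\le C\zeta$, where
$$\zeta=s_1^2\exp(-\kappa/s_1-1/s_2),\qquad s_1=\log(Y/Y_1),\quad s_2=\log(Y_2/Y).$$
\item[(iii)] For $Y_0\le Y\le Y_3$ the profiles are regular, $\Omega,-g_\theta,\fd\ge c$, and $T\cdot g\ge|T|(c+\sqrt\fd)$.
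\item[(iv)] There are regular functions $\varphi_1,\dots,\varphi_4$ of $Y$, supported in $(Y_1,Y_2)$, such that the matrix $\int(1,W,G/Y,G/Y^2)\varphi_i\,dY$ has a bounded inverse.
\end{enumerate}
\end{proposition}

Most of the construction takes place in the \emph{limit system}. In it the profiles do not depend on $\ell$, and we set $h=0$ and $1/M=0$ in the profile form of \eqref{e.prim}--\eqref{e.stress}. Then $E$ and the second $z$-derivatives drop out. With
$$\sD_a=Y\partial_Y+\tfrac12\eta\partial_\eta-a,\qquad\sZ_a=(1-\eta^2)\partial_\eta-2\eta(Y\partial_Y-a),$$
we get $T=\cT-g$, where
\begin{equation}\label{e.cT}
R^2\cT_\theta=\sD_1I+\sZ_{1/2}J-G\,\sZ_{1/2}\Psi,\qquad R\cT_z=\sD_{1/2}\Psi+\sZ_0\Sigma-W\sZ_{1/2}\Psi+Y\sZ_{-1}P.
\end{equation}
Observe that $\cT$ contains no $Y$-derivative of $G$ or $W$. With $l=YG_Y/G$ we have $g_\theta/\Omega=2l-2$ and
\begin{equation}\label{e.Q}
\partial_Y(R^2\cT_\theta)=-\cQ G,\qquad\cQ=\Big(\frac{(1-\eta^2)\Psi_\eta+\eta\Psi}Y-1\Big)l-\Big(\frac\eta2+(1-\eta^2)W\Big)\partial_\eta\log G.
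\end{equation}
The \emph{$K$-dilation} $(G,W)\mapsto(\sqrt KG,W)(Y/K,\eta)$ multiplies $\cT$ by $\sqrt K$ and divides $g$ and $\Omega$ by $\sqrt K$. For large $K$ it makes the viscous term $g$ negligible in $T$.

\subsection{The inviscid profile}

In the next lemma the constants do not depend on $\lambda$. The primitives are normalized by $\Psi=I=J=\Sigma=0$ at $Y=0$ and $P=0$ at $Y=\infty$.

\begin{lemma}\label{l.inv}
For every small $\lambda>0$ there are profiles $G>0$ and $W$, regular on compact subsets of $(0,\infty)\times[-1,1]$, and numbers $B,G_e\simeq1$, $R_e=\sqrt{2Y_e}\ge e^{c/\lambda}$ and $j=O(R_e)$, such that, with $s=\log(Y_e/Y)$:
\begin{enumerate}
\item[(a)] $G=BY^{3/4}e^{-\eta^2}$ and $W=2\eta$ for $Y\le1$.
\item[(b)] \eqref{C} holds with $\cT$ in place of $T$ whenever $s\ge1$.
\item[(c)] For $s\le3$ we have $G=\partial_Y(Y\sG)$ and $W=\partial_Y(R\sG)/\sqrt2$, with $\sG=G_e\exp(\lambda\int_0^s\iota)$. For $1\le s\le3$ we have $\cT=\lambda(\mathbf t+O(\lambda))$, where $\mathbf t=-G_e(\frac12,\frac1{\sqrt2})$.
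\item[(d)] At $Y=Y_e$ we have $\Sigma=0$. Up to errors which are $O(e^{-c/\lambda})$ in $C^3_\eta$ after division by $R_e$, $Y_e$ and $R_e$ respectively,
$$\Psi=R_eG_e/\sqrt2,\qquad I=Y_eG_e+2j\eta,\qquad J=R_eG_e^2/\sqrt2+j.$$
\end{enumerate}
\end{lemma}

\begin{proof}
\step{1}{the stretched region} Take $G=Be^{-\eta^2}G_0(Y)$ and $W=\eta W_0(Y)$. Here $G_0=Y^{3/4}$ for $Y\le1$, $G_0$ is constant for $Y\ge2$, and $0\le l\le\frac34$. The function $W_0$ equals $2$ for $Y\le2$ and decreases to $0$, with $|W_0'|\le\delta_1/(Y\log Y)$. This is possible for every $\delta_1>0$. Let $W_0$ vanish near some $Y_*=Y_*(\delta_1)$, and take $B^2=Y_*$. Step 2 continues $G$ beyond $Y_*$ as an even function of $\eta$ with $\|G\|_{C^2_\eta}\le CB$, where $C$ is absolute.

By \eqref{e.Q}, $\cQ\ge l+\eta^2$, so $\cT_\theta<0$. For $Y\le2$ we have $g_z=0$ and $-2\Omega\le g_\theta<0$. Thus $\fd\le0$ and \eqref{C} holds. For $2\le Y\le Y_*$ we have $g/\Omega=(-2,b)$, and with absolute constants,
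$$-R^2\cT_\theta\ge cB(1+\eta^2Y),\qquad|R\cT_z|\le C|\eta|B^2\log Y,\qquad|b|\le\frac{C\delta_1R|\eta|}{B\log Y}.$$
The second bound follows from \eqref{e.cT}, because $\cT_z$ is odd in $\eta$. Hence $|b||\cT|\le C\delta_1|\cT_\theta|$. Since $\fd=b^2\Omega^2$, this gives \eqref{C} for small $\delta_1$. We now fix $\delta_1$, $Y_*$ and $B$.

\step{2}{definition of the outer region} Choose a regular function $\nu_1\ge0$, supported in an interval $(\xi_0,\xi_1)$ with $\xi_0>0$, such that
$$(\nu_1^2)'<1+\nu_1^2,\qquad\int\nu_1^2e^{-2\xi}d\xi>\tfrac14.$$
This can be done since $\int_0^\infty(e^\xi-1)e^{-2\xi}d\xi=\frac12$. Let $\nu_0$ increase from $0$ to $1/\sqrt2$ on $[\xi_1,\xi_1+1]$, with $(\nu_0^2)'<1$. Let $a$ decrease from $1$ to $0$ on $[\xi_1+1,\xi_1+4]$, with $|a'|\le\frac12$. Both are constant elsewhere.

Put $\sigma=\log(Y/Y_*)$. Define $\xi(\sigma)$ by $\xi(0)=0$ and $\xi'=\lambda\iota(\sigma)\iota(\sigma_*-\sigma)$, where $\sigma_*$ is such that $\xi(\sigma_*)=\xi_1+5$. Let $Y_e=Y_*e^{\sigma_*}$. For $Y\ge Y_*$ set
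$$\sG=BG_0(2)e^{-\xi-a(\xi)\eta^2},\quad\sV=\nu\sG,\quad\nu=\nu_0(\xi)+\mu(\eta)\nu_1(\xi),\qquad G=\partial_Y(Y\sG),\quad W=\partial_Y(R\sV).$$
Then (a) and the formulas for $G,W$ in (c) hold. We have $\Sigma(Y_e)=\frac12\int(R^2W^2-\frac12G^2)\,dY/Y$. Therefore $\lambda\Sigma(Y_e)$ is a fixed positive multiple of
$$e^{-2\eta^2}\Big[\mu^2\int\nu_1^2e^{-2\xi}d\xi-\int_0^\infty(\tfrac12-\nu_0^2)e^{-2\xi}d\xi\Big]+O(\lambda).$$
The exact expression is affine in $\mu^2$, with coefficients that are even in $\eta$. So $\Sigma(Y_e)=0$ for an even function $\mu=\mu_0+O(\lambda)$ with constant $\mu_0\in(0,1)$. In particular $\eta\mu'=O(\lambda\eta^2)$.

The differences $I-Y\sG$ and $\Psi-R\sV$ are bounded and independent of $Y$. In $J(Y_e)=\int WG\,dY$, the range $\xi\le\xi_1+4$ contributes $O(R_ee^{-c/\lambda})$. The rest is $O(R_e)$ and independent of $\eta$, and this defines $j$. Since $j/Y_e=O(1/R_e)$, (d) follows.

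\step{3}{the cone condition in the outer region} On a fixed bounded range of $\sigma\ge0$, the profile converges as $\lambda\to0$ to one with $g/\Omega=(-2,0)$ and $\cT_\theta<0$. So \eqref{C} holds there.

Next let $\sigma$ exceed a large constant, with $\xi\le\xi_0$. Here $W=0$, $l=-\lambda$ and $\cQ\ge\lambda/2+\eta^2$. Hence
$$-R^2\cT_\theta\ge c(1+\lambda Y+\eta^2Y),\qquad|R\cT_z|\le C|\eta|\sigma.$$
Condition \eqref{C} reads $\cT_\theta<0$ and $\lambda\cT_z^2<\cT_\theta^2$. It holds because $\lambda\cT_z^2/\cT_\theta^2\le C\lambda\sigma^2/(1+\lambda Y)\le C\lambda\log^2\lambda$.

Finally let $\xi\ge\xi_0$ and $s\ge1$, so that $R\ge e^{c/\lambda}$. By \eqref{e.cT},
$$\cT=(\tfrac12\sD_0\sG,\ \sD_0\sV)+O(e^{-c/\lambda}),\qquad g/\Omega=(-2,-\nu)+O(\lambda).$$
Put $\gamma=-\sD_0\log\sG\ge\lambda/2+a\eta^2$. The main term of $\cT$ is $\gamma\sG(-\frac12,e)$, where $e=-\nu+\gamma^{-1}\sD_0\nu$ is bounded. For the main terms, \eqref{C} reads $1-\nu e>\nu\sqrt{1/4+e^2}$. This is equivalent to
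$$\gamma^{-1}\sD_0(\nu^2)<1+\tfrac74\nu^2.$$
Where $\sD_0\nu\ne0$ we have $\gamma=\lambda+\eta^2$ and $\sD_0(\nu^2)=\lambda\partial_\xi(\nu^2)+O(\lambda\eta^2)$. So the inequality holds with a margin independent of $\lambda$. This proves (b) and the rest of (c).
\end{proof}

\subsection{Proof of Proposition \ref{p.back}}

The parameters are chosen in the order $\lambda$, $P_0$, $\beta_0$, $A$, $\omega$, $\kappa$, $N$, $h_0$. Steps 1 to 4 take place in the limit system. We say that a profile is \emph{relaxed} at a point if
\begin{equation}\tag{R}\label{R}
\text{\eqref{C} holds for }T=\cT-g,\qquad\text{and}\qquad(\cT+2\Omega e_\theta)\cdot g>0.
\end{equation}
This is an open condition. Since $T\cdot g=(\cT+2\Omega e_\theta)\cdot g-\fd$, the second half implies the first when $\fd\le0$, and the first implies the second when $\fd\ge0$.

\step{1}{leaving the core} Let $P_0(\eta)$ be a polynomial with $P_0'(0)>0$ which is close in $C^4$ to the even function $P(0,\eta)$ of Lemma \ref{l.inv}. We use the exact solution of Lemma \ref{l.core} and the notation introduced there. Choose $\beta_0$ so small that $\mathsf c\ge c>0$ on $\{\chi\le0.9\}$. Put $Y_1=2/A$.

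Consider first the \emph{frozen} profile, which equals the core for $Y\le Y_1$ and has $\Omega$ and $W$ independent of $Y$ on $[Y_1,11]$. We have $H\Theta'=2\chi$ and $|\Theta'|\le C\sqrt\chi$. So for $Y\le11$, $A$ large and $\omega$ small, \eqref{e.Q} and \eqref{e.cT} give
$$\cQ=1+2A\chi+O(\sqrt\chi+1/A)\ge\tfrac34+\tfrac32A\chi,\qquad\partial_Y(R\cT_z)=\mathsf c+O(1/A).$$
In particular $\cT_z>0$ where $\chi\le0.9$. The function $\alpha=-\cT_\theta/\Omega$ satisfies
\begin{equation}\label{e.alpha}
\alpha G=\int_0^Y\cQ G,\qquad Y\alpha_Y=Y\cQ-l\alpha.
\end{equation}
Thus $\alpha>0$. In the core $\cT=g$, so $g_\theta<0$ and $l<1$ there. It follows from \eqref{e.alpha} that $\alpha\ge3Y/8$.

Where $\chi\ge0.9$, we have $\alpha>2$ at $Y_1$. Indeed $(x\mathcal J(x))'=J_0(2\sqrt x)<0$ for $1.8\le x\le2$. The inequality $\alpha>2$ persists for $Y\ge Y_1$, because $Y\cQ>2$ and $l\le1$. The core satisfies \eqref{U} at $Y_1$: where $\chi\ge0.9$ because $g_\theta<-2\Omega$, and elsewhere because $g_z>\Omega$ when $\omega$ is small.

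At each point of $[Y_1,11]\times[-1,1]$ we now know that $\cT_z\neq0$ or $\alpha>2$. By a partition of unity there is therefore a regular field $\mathbf d$ with
$$\mathbf d_\theta<0,\qquad\mathbf d\cdot(\cT+2\Omega e_\theta)>0.$$
We may take $\mathbf d=g^c/\Omega^c$ near $Y_1$, where the superscript refers to the core, and $\mathbf d=-e_\theta$ for $Y\ge10$. Define the actual profile on $[Y_1,11]$ by integrating
$$g/\Omega=(1-\iota)\,g^c/\Omega^c+\kappa\iota\,\mathbf d,\qquad\iota=\iota(s_1/\kappa).$$
As $\kappa\to0$, the functions $\Omega$, $W$, their $\eta$-derivatives and $\cT$ converge to those of the frozen profile. For $s_1\ge\kappa$ we have $g=\kappa\Omega\mathbf d$ and $\fd<0$, so \eqref{R} holds. For $0<s_1\le\kappa$ the profile differs from the core by $O(\kappa\iota)$, together with its $\eta$-derivatives. Hence
\begin{equation}\label{e.inner}
T=\iota(s_1/\kappa)\,(g^c+O(\kappa)).
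\end{equation}
There $g/\Omega$ is $g^c/\Omega^c$ multiplied by a factor in $(0,1]$. So \eqref{R} holds again, with a uniform margin in \eqref{C}.

\step{2}{joining the inviscid profile} For $Y\ge11$ keep $W=W(11,\eta)=2\eta+O(1/A)$. First lower $l$ to $\frac34$. Then interpolate $\partial_\eta\log G$ linearly between its value at $Y=11$ and $-2\eta$, so slowly in $\log Y$ that $\frac23\le l<1$. By \eqref{e.Q} and Step 1, $\cQ\ge\frac13$ throughout. So $\alpha>2$ by \eqref{e.alpha}, and \eqref{R} holds.

Beyond a radius depending only on $A$ we then have $G=c_1\omega Y^{3/4}e^{-\eta^2}$, with $c_1^{\pm1}$ bounded in terms of $A$. This is the $K$-dilation of the profile in Lemma \ref{l.inv}(a), with $K=(B/c_1\omega)^4$. Note that $K\to\infty$ as $\omega\to0$. On $[K/2,K]$ we interpolate $W$ to $2\eta$. For $Y\ge K$ we use the dilated profile of Lemma \ref{l.inv}.

Undo the dilation. For $\frac12\le Y\le Y_e$, the profile, its shear and its primitives are then as close as we wish in $C^3_\eta$ to those of Lemma \ref{l.inv}. For this it suffices to take $P_0$ close to $P(0,\cdot)$, then $A$ large, then $\omega$ small. Put $Y_2=KY_e$. By Lemma \ref{l.inv}(b), \eqref{R} holds for $Y_1<Y\le Y_2/e$. For $s_2\le3$ we have $g/\Omega=(-2,-1/\sqrt2)+O(\lambda)$. So \eqref{U} holds there, and the vector $\mathbf t$ satisfies \eqref{C} with a fixed margin.

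\step{3}{making the shear unstable} Take a compact rectangle which starts slightly after $Y_1$ and ends at $s_2=3$, so that \eqref{U} holds near both ends. At each of its points freeze $\cT$ and $\Omega$. Let $\mathcal O$ be the open set of vectors $g$ which satisfy \eqref{R} and \eqref{U}.

The set $\{\fd\le0\}$ is a disc with $0$ on its boundary. Its part satisfying \eqref{R} is the cap $\{(\cT+2\Omega e_\theta)\cdot g>0\}$, which is the convex hull of an open arc of the circle $\{\fd=0\}$. A thin outer collar of this arc is a connected subset of $\mathcal O$ whose convex hull contains the cap. For small $\delta'>0$, the vector
$$\max\big(1,\ \delta'-2\Omega g_\theta/|g|^2\big)\,g$$
is a continuous section of $\mathcal O$, equal to $g$ near the ends. It lies in the component of the collar if $\fd\le0$, and in the component of $g$ otherwise.

Lemma \ref{l.gromov} thus gives loops $\vartheta\mapsto g+\partial_\vartheta\mathcal B(Y,\eta,\vartheta)$ in $\mathcal O$, with $\mathcal B$ periodic in $\vartheta$ and zero near the ends. By approximation we may take $\mathcal B$ regular. Add $N^{-1}\mathcal B_\theta$ to $\Omega$ and $N^{-1}R\mathcal B_z$ to $W$, evaluated at $\vartheta=N\log R$. This changes $\Omega$, $\cT$ and the primitives by $O(1/N)$. It changes $g$ to $g+\partial_\vartheta\mathcal B+O(1/N)$. For large $N$, both \eqref{U} and \eqref{C} now hold for $Y_1<Y\le Y_2/e$.

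\step{4}{the outer edge} Take the exact solution of Lemma \ref{l.ext} with $\Gamma_\infty=\sqrt KG_e$. Replace its primitives $I$ and $J$ by
$$I+\Xi_z,\qquad J-\Xi_t+\Xi_{zz},\qquad\text{where }\Xi=\tfrac23K^{3/2}jM^2q^{3/2}.$$
Its stress \eqref{e.stress} is still zero. Define $U^{\rm out}$ for $s_2\le3$ by adding to this solution the $K$-dilation of the profile in Lemma \ref{l.inv}(c) minus its value for $\sG\equiv G_e$. The primitives of $U^{\rm out}$ are integrated inward from $Y_2$. The added terms are, before dilation, $Y(\sG-G_e)$ in $I$ and $R(\sG-G_e)/\sqrt2$ in $\Psi$. Insert them in \eqref{e.cT} and in $g$, and note that the exact solution does not depend on $z$. With $R_1=R/\sqrt K$ we find
\begin{equation}\label{e.outer}
T^{\rm out}=\lambda\sqrt K\,\iota(s_2)\big(\mathbf t+O(\lambda+R_e^{-1}+K^{-1})\big)+\frac{4\lambda}{\sqrt KR_1^2}\,\iota'(s_2)\big(\mathbf t+O(\lambda)\big).
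\end{equation}
So $U^{\rm out}$ satisfies \eqref{U} and \eqref{C} with a uniform margin, and $|T^{\rm out}|\simeq\zeta$.

\step{5}{gluing} We return to an admissible $M$. The field $U^{\rm out}$ is defined as in Step 4. Let $U^{\rm in}$ have the profiles $(G,\Psi)$ of Step 3, plus a cut-off times the difference between the true core and its limit. The cut-off equals $1$ on a neighbourhood of $[0,Y_1]$. The primitives of $U^{\rm in}$ are those of the true core, continued outward. As $h_0\to0$, the profiles of both fields converge to those of the limit system, with all derivatives and uniformly in $\ell$.

The ratio $T/\zeta$ also converges uniformly. Indeed, near an edge $s_i=0$, the functions $I$ and $\psi$ differ from those of an exact solution by terms whose derivatives of order $k$ are $O(s_i^{4-2k}\zeta)$. Each integration from the edge gains a factor $s_i^2$. In \eqref{e.stress} these terms are differentiated at most twice more often than they are integrated. This includes $E$, which enters $T_z$ only through $\partial_z\iint E\,dy\,dy$.

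It remains to join the two fields on the patch $2\le s_2\le3$. Undo the dilation and normalize as in Lemma \ref{l.inv}(d), with $P$ multiplied by $Y_e$. By that lemma and Lemma \ref{l.ext}, the two fields and their primitives differ on the patch by $O(e^{-c/\lambda})$, plus errors which the later parameters make as small as we wish. Interpolate $G$ and $\Psi$ between the two fields, and add $\sum c_i(\eta,\ell)\varphi_i(Y)$ to $G$. The resulting change in $(I,J,\Sigma,P)$ at the end of the patch is quadratic in $(c_i)$, with linear part
$$\int\big(1,\ W,\ -G/2Y,\ G/2Y^2\big)\sum c_i\varphi_i\,dY.$$
Up to relative errors $O(\lambda)$, the four weights are multiples of $1$, $Y^{-1/2}$, $Y^{-1}$ and $Y^{-2}$. We may therefore choose the $\varphi_i$, supported in the patch, so that (iv) holds. The inverse function theorem gives regular $c_i=O(e^{-c/\lambda})$ for which all primitives agree with those of $U^{\rm out}$ at $s_2=2$. On the patch, $\cT/\sqrt K$ has changed by $o(\lambda)$, whereas it was $\lambda(\mathbf t+O(\lambda))$. So \eqref{U} and \eqref{C} persist.

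This gives (ii) and (iii), by \eqref{e.inner} and \eqref{e.outer}, for $Y_0$ and $Y_3$ close to $Y_1$ and $Y_2$. Property (i) and the smoothness follow from Lemmas \ref{l.core} and \ref{l.ext}.\qed

\section{Cancellation of the stress up to an exponentially small force}\label{s.waves}

In this section we prove the following result.

\begin{theorem}\label{t.general}
There are $h_0,\delta,C>0$ such that for every $h_0$-admissible $M$ there is a solution $(u,p,f)$ of \eqref{e.ns}, smooth on $(\R^3\times(-\infty,0])\setminus\{0\}$, with the following properties.
\begin{enumerate}
\item[(a)] $|u|\le CM_*(q+y)/\sqrt{q+y}$ everywhere, and $|u|\ge M_*(y)/(Cr)$ for $y\ge Cq$.
\item[(b)] $f$ is supported in $\{q/C\le y\le Cq\}$, and for $|\alpha|+k\le M^\delta$,
$$|\partial_x^\alpha\partial_t^kf|\le M^{C(|\alpha|+k)}\,q^{-(3+|\alpha|+2k)/2}\,e^{-M^\delta}.$$
\item[(c)] $u=\curl\mathbf A+u^\circ e_\theta$, where $\mathbf A$ and $u^\circ e_\theta$ are smooth on the same set and $u^\circ$ is axisymmetric.
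\end{enumerate}
\end{theorem}

We use only the statement of Proposition \ref{p.back}, and the auxiliary letters of its proof are released.

\subsection{The fast variable and jets}

Put
$$\ep=1/M,\qquad\Lambda=M^{2\delta},\qquad S=\Lambda^4,\qquad\mu=S^{-3/2},\qquad\rho=\Lambda^{-C_*}.$$
We choose $C_*$ large, then $\delta$ small, then $h_0$ small. We work on $\mathcal A=\{Y_0\le Y\le Y_3\}$. Extend $\zeta$ by zero, and define the profiles
$$\zeta_*=\zeta+e^{-\Lambda},\qquad T_*=T+e^{-\Lambda}g.$$
Since $g$ lies in the convex cone \eqref{C}, $T_*$ satisfies \eqref{C} with a uniform margin on all of $\mathcal A$, and $|T_*|\simeq\zeta_*$.

The corrections are functions of $(Y,\eta,\ell)$ and of one more variable $\phi$. In the end they are evaluated at
$$\phi=t+\int^rr'M_*(r'^2/2)^{-0.999}\,dr'.$$
Locally they are periodic in $\phi$, with a period which is a power of $2$ comparable to $Sq/M$. The mean $\langle\cdot\rangle$ over $\phi$, and the inverse $\partial_\phi^{-1}$ on functions of mean zero, do not depend on which period is used.

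All estimates are made at a base point, in its \emph{local units}: $\sqrt q$ for length, $M/\sqrt q$ for velocity, and $q/M$ for $t$ and $\phi$. In these units the viscosity is $\ep$. The quantities $r,\Omega,w,g$ are $O(1)$, $U_r=O(\ep)$, and the stress $T_*$ has size $\ep\zeta_*$. By \eqref{e.der}, the physical derivatives act as
\begin{equation}\label{e.fast}
\partial_t=\partial_\phi+\ep\mathcal X_t,\qquad\partial_z=\ep\mathcal X_z,\qquad\partial_r=\lambda\partial_\phi+\mathcal X_r,\qquad\lambda=\lambda(r)\simeq\ep^{-0.001}.
\end{equation}
Here the $\mathcal X$ are regular vector fields in $(Y,\eta,\ell)$. For $m\le2\Lambda$ define, at the base point,
$$|F|_m=\sum_{|\alpha|\le m}\frac{\rho^{|\alpha|}}{\alpha!}\,|\partial^\alpha_{Y,\eta,\ell,\phi}F|.$$
This is a Banach algebra norm on $m$-jets, and $|\partial F|_{m-1}\le m\rho^{-1}|F|_m$. For large $C_*$, the nonconstant part of the jet of a regular function has norm at most $C\rho$. By Lemma \ref{l.markov}, that of the profile $T_*$ has norm at most $\zeta_*/\Lambda$. \emph{No constant below depends on $m$.} Estimates are understood in these norms.

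\subsection{Pulses}

Take a partition of unity $\sum\chi^2=1$ on $\mathcal A$, with bounded overlap, subordinate to cells of side $\simeq S^{-3}$ in $(Y,\eta,\ell)$. It is obtained from grids of mesh $S(n)^{-3}$ and a partition in $\ell$ subordinate to the intervals $|\ell-n|<1$. For large $C_*$ we have $|\chi|_m\le C$. Fix a reference point in each cell. A \emph{label} $\gamma$ is a cell together with a sign.

To each label attach a period, which is a power of $2$ and lies between $C_0S$ and $2C_0S$ in the local units of the reference point. Colour the labels with a bounded number of colours, so that distinct labels whose cells meet have different colours. Give the colours points $c_i\in\R/\Z$ with $c_i\neq c_j$ and $2c_i\ne c_j$ for $i\neq j$. The \emph{slots} of $\gamma$ are the $\phi$-intervals of length $4S$ centred at $c_i$ times its period, modulo that period. Labels whose cells meet have periods in ratio $\frac12$, $1$ or $2$. So their slots are disjoint if $C_0$ is large. In a slot we measure $\phi$ from the centre. We let $\vartheta(\phi)$ be a cut-off supported in $|\phi|<2S$ and equal to $1$ on $|\phi|\le S$.

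Fix a label. At its reference point put
$$\mathbf n=g/|g|,\qquad\mathbf e=\pm\mathbf n^\perp,\qquad\lambda_0^2=-2\Omega\mathbf n_\theta(|g|+2\Omega\mathbf n_\theta)\ge c,\qquad\ep k^2=\lambda_0(1+s_*^2)^{-3/2}.$$
Here $\mathbf n$ and $\mathbf e$ lie in the $(e_\theta,e_z)$ plane, and $s_*$ is a large constant. Choose $k_\theta\in\Z$ and $k_z\in\R$ with $(k_\theta/r,k_z)=k(\mathbf e-\mu g/|g|^2)+O(1)$ at that point. With $\varpi=k_\theta\Omega+k_zw$, define on the cell and its slots
$$\Phi=k_\theta\theta+k_zz+ks_*r-\varpi\phi+\int^r\lambda\varpi\,dr',\qquad\bk=\nabla\Phi,$$
where the integral starts at the value of $Y$ of the reference point. By \eqref{e.fast}, $\partial_r\Phi=ks_*-\varpi_r\phi$. On the cell, $\varpi_r=-k\mu+O(kS^{-3})$. With $s=s_*+\mu\phi$ we obtain
\begin{equation}\label{e.phase}
\bk=k(se_r+\mathbf e)+O(k\mu),\qquad\partial_\phi\bk=O(k\mu),\qquad(\partial_t+U\cdot\nabla)\Phi=O(\ep^{1/2}\lambda\Lambda^C).
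\end{equation}
Let $\mathsf Ab=(-2\Omega b_\theta,\ (2\Omega+g_\theta)b_r,\ g_zb_r)$. For $j\in\Z\setminus\{0\}$, the principal equation for a wave $(b,\pi)e^{ij\Phi}$ is
\begin{equation}\label{e.pulse}
\mathcal L_j(b,\pi):=\partial_\phi b+\mathsf Ab+\ep j^2|\bk|^2b+ij\bk\pi=F,\qquad\bk\cdot b=0.
\end{equation}
Its envelope will be
$$\cP(\phi)=\exp\int_0^\phi\Big(\frac{\lambda_0}{\sqrt{1+s^2}}-\ep k^2(1+s^2)\Big)d\phi',\qquad e^{-C\mu\phi^2}\le\cP\le e^{-c\mu\phi^2}.$$
In particular $\cP\le e^{-c\Lambda^2}$ wherever $\vartheta\neq1$.

\begin{lemma}\label{l.pulse}
\emph{(i)} If $F$ vanishes near $\phi=-2S$, the solution $(b,\pi)=\mathcal S_jF$ of \eqref{e.pulse} with $b(-2S)=0$ satisfies
$$j^2|b|_m+|j|k|\pi|_m\le CS\,\cP\,\sup_\phi\big(|F|_m/\cP\big).$$
\emph{(ii)} For $j=1$ and $F=0$ there is a solution $(\mathbf h,\pi^{\mathbf h})$ with $\mathbf h$ real and $|\mathbf h|_m+k|\pi^{\mathbf h}|_m\le C\cP$, which has the following property. Put $\mathsf H_\pm=-2\langle\vartheta^2\mathbf h_r(\mathbf h_\theta,\mathbf h_z)\rangle$ for the two labels of a cell. Then $T_*=(\mathsf a^0_+)^2\mathsf H_++(\mathsf a^0_-)^2\mathsf H_-$ on the cell, with $\mathsf a^0_\pm>0$ and
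$$|\mathsf a^0_\pm|_m\le\Lambda^C\sqrt{\ep\zeta_*},\qquad|1/\mathsf a^0_\pm|_m\le\Lambda^C/\sqrt{\ep\zeta_*},\qquad|(\mathsf H_+,\mathsf H_-)^{-1}|_m\le\Lambda^C.$$
\end{lemma}

\begin{proof}
The pressure is given by $ij|\bk|^2\pi=\bk\cdot(F-\mathsf Ab)+\partial_\phi\bk\cdot b$. Freeze the coefficients at the reference point and replace $\bk$ by $k(se_r+\mathbf e)$. In the coordinates $b=b_1(e_r-s\mathbf e)+b_2\mathbf n$, the projection of $-\mathsf A$ on $\bk^\perp$ is
$$(b_1,b_2)\mapsto\Big(\frac{2\Omega\mathbf n_\theta}{1+s^2}\,b_2,\ -(|g|+2\Omega\mathbf n_\theta)\,b_1\Big).$$
Its eigenvalues are $\pm\lambda_0/\sqrt{1+s^2}$. Its eigenvectors are $e_r-s\mathbf e\mp B(s)\mathbf n$, where $B(s)=\sqrt{1+s^2}\,(|g|+2\Omega\mathbf n_\theta)/\lambda_0$. Use their projections on the true plane $\bk^\perp$ as a basis. By \eqref{e.phase}, equation \eqref{e.pulse} becomes
$$\partial_\phi\xi=\Big[\frac{\lambda_0}{\sqrt{1+s^2}}\operatorname{diag}(1,-1)-\ep k^2j^2(1+s^2)+\mathcal E\Big]\xi+F',\qquad|\mathcal E|_m\le Cj^2\mu,\quad|F'|_m\le C|F|_m.$$
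We regard this as an equation for the jet of $\xi$, and include in $\mathcal E$ the nonconstant parts of the jets of the scalar coefficients. Since $\mu S=S^{-1/2}$ is small, Gronwall's lemma bounds the propagator from $\phi'$ to $\phi\ge\phi'$ by $Ce^{-c(j^2-1)(\phi-\phi')}\cP(\phi)/\cP(\phi')$. This proves (i).

For (ii), take $\xi(-2S)=\cP(-2S)(1,0)$. By the equation, the nonconstant part of its jet is $O(\rho\cP(-2S))$. Duhamel's formula then gives $\mathbf h=\cP(e_r-s_*\mathbf e-B(s_*)\mathbf n+O(S^{-1/2}))$. Hence
$$\mathsf H_\pm=2\langle\vartheta^2\cP^2\rangle\big(B(s_*)\mathbf n\pm s_*\mathbf n^\perp+O(S^{-1/2})\big),\qquad\langle\vartheta^2\cP^2\rangle\simeq S^{-1/4}.$$
As $s_*\to\infty$, the squared cosine of the angle between these vectors and $\mathbf n$ tends to $\fd/|g|^2$. So the cone they span exhausts \eqref{C}. For a large fixed $s_*$, both coordinates of $T_*$ in the basis $\mathsf H_\pm$ are comparable to $S^{1/4}\ep\zeta_*$. The nonconstant parts of their jets are relatively small. Their square roots and the inverses of these are therefore given by convergent power series in the jet algebra.
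\end{proof}

\subsection{Proof of Theorem \ref{t.general}}\leavevmode

\step{1}{the ansatz} The unknown is $X=(\mathsf a'_\gamma,b'_{\gamma,j},\pi'_{\gamma,j},\tilde u,\tilde\psi,\tilde p,c)$.
\begin{itemize}
\item The functions $\mathsf a'_\gamma$, defined on the cells, and $c=c(\eta,\ell)\in\R^4$ are real and independent of $\phi$.
\item The functions $\tilde u,\tilde\psi,\tilde p$ are real and have mean zero in $\phi$.
\item The amplitudes $(b',\pi')_{\gamma,j}$ are supported in the support of $\chi\vartheta$ and satisfy $\bk\cdot b'=0$. They are conjugated under $j\mapsto-j$, and only finitely many $j$ occur.
\end{itemize}
Set
$$(b,\pi)_{\gamma,\pm1}=(\mathsf a^0_\gamma+\mathsf a'_\gamma)\chi\vartheta\,(\mathbf h,\pm\pi^{\mathbf h})+(b',\pi')_{\gamma,\pm1},$$
and $(b,\pi)_{\gamma,j}=(b',\pi')_{\gamma,j}$ for $|j|\ge2$. Define $a_{\gamma,j}$ by
$$a_je^{ij\Phi}=\curl\Big(\frac{i\bk\times b_j}{j|\bk|^2}e^{ij\Phi}\Big).$$
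Then $a_j-b_j$ is $(jk)^{-1}$ times a first order expression in $b_j$. We take
$$u=U+u'+\sum_{\gamma,j}a_{\gamma,j}e^{ij\Phi_\gamma},\qquad p=P+\tilde p+\bar p+\sum_{\gamma,j}\pi_{\gamma,j}e^{ij\Phi_\gamma},$$
where $u'=(\tilde u+\bar u)e_\theta+\curl(\tilde\psi e_\theta/r)$, $\bar u=r^{-1}\sum c_i\varphi_i$, and $\bar p$ is defined below. The field $u$ is divergence free. Distinct labels have disjoint supports, so
$$\NS(u,p)=\mathsf N+\sum_{\gamma,\,j\neq0}\big(\mathcal L_j(b_{\gamma,j},\pi_{\gamma,j})-F_{\gamma,j}\big)e^{ij\Phi_\gamma},$$
$$\mathsf N=\NS(U+u',P+\tilde p+\bar p)+\nabla\cdot\sum_{\gamma,j}a_{\gamma,j}\otimes a_{\gamma,-j}.$$
Here $-F_j$ is the sum of the following terms:
\begin{itemize}
\item[(F1)] $(\ep\mathcal X_t+U_r\partial_r+w\partial_z)a_j$, the part of $a_j\cdot\nabla U$ which contains $U_r$ or $\partial_zU$, and the term $ij[(\partial_t+U\cdot\nabla)\Phi]a_j$;
\item[(F2)] $(\partial_\phi+\mathsf A+\ep j^2|\bk|^2)(a_j-b_j)+\nabla\pi_j-\ep(\Delta+2ij\bk\cdot\nabla+ij\nabla\cdot\bk)a_j$;
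\item[(F3)] $u'\cdot\nabla a_j+a_j\cdot\nabla u'+ij(u'\cdot\bk)a_j$;
\item[(F4)] $\sum_{j'+j''=j}\big(a_{j'}\cdot\nabla a_{j''}+ij''((a_{j'}-b_{j'})\cdot\bk)\,a_{j''}\big)$.
\end{itemize}

\step{2}{the averaged equations} Let $Q=\langle u'\otimes u'+\sum a_{\gamma,j}\otimes a_{\gamma,-j}\rangle$. Let $\chi_0(Y)$ increase from $0$ to $1$ inside $(Y_1,Y_2)$. At fixed $(z,t)$ put
$$[E]=\int_{Y=Y_0}^{Y=Y_3}E\,dr,\qquad\mathcal IE=\int_{Y=Y_0}^{r}E\,dr'-\chi_0\,[E].$$
The operator $\mathcal I$ preserves bounds by $\zeta_*$, because $\zeta_*$ is monotone near each edge. Define
\begin{gather*}
E_1=(2U_\theta\bar u+Q_{\theta\theta}-Q_{rr})/r,\qquad\bar p=\mathcal IE_1-Q_{rr},\\
E_2=r^2\bar u,\qquad E_3=r^2(w\bar u-\ep\partial_z\bar u+Q_{z\theta}),\qquad E_4=r(Q_{zz}+\bar p),\\
V_\theta=T_{*\theta}+Q_{r\theta}+U_r\bar u-\ep r\partial_r(\bar u/r)+r^{-2}(\partial_t\mathcal IE_2+\partial_z\mathcal IE_3),\\
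V_z=T_{*z}+Q_{rz}+r^{-1}\partial_z\mathcal IE_4.
\end{gather*}
Write $\mathsf N$ in divergence form and use \eqref{e.res}. The terms linear in $\tilde u,\tilde\psi,\tilde p$ have mean zero. With $\chi_0'=\partial_r\chi_0$ we get
\begin{equation}\label{e.mean}
\begin{split}
r^2\langle\mathsf N_\theta\rangle&=\partial_r\big(r^2(V+T-T_*)_\theta\big)+\partial_t(\chi_0'[E_2])+\partial_z(\chi_0'[E_3]),\\
r\langle\mathsf N_z\rangle&=\partial_r\big(r(V+T-T_*)_z\big)+\partial_z(\chi_0'[E_4])+\partial_z\langle Q^\circ\rangle,\\
\langle\mathsf N_r\rangle&=-\chi_0'[E_1]+\partial_zQ_{rz},
\end{split}
\end{equation}
with $Q^\circ=0$. To absorb the last term, we replace $E_1$ from now on by $E_1-\partial_zQ_{rz}$, in the definition of $\bar p$ as well. Then the third line of \eqref{e.mean} becomes $\langle\mathsf N_r\rangle=-\chi_0'[E_1]$, and the first two are unchanged. So we need $V=0$ and $[E_i]=0$.

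Apart from the term $\ep\partial_z\bar u$, the part of $([E_i])_i$ which is linear in $c$ is $\mathsf Bc$. Up to row operations, $\mathsf B$ is the matrix of Proposition \ref{p.back}(iv), so it has a bounded inverse. We single out the principal part of $Q$ by writing
\begin{equation}\label{e.V}
V=T_*+\mathsf R-\sum_\gamma\chi^2(\mathsf a^0_\gamma+\mathsf a'_\gamma)^2\mathsf H_\gamma=\mathsf R-\sum_\gamma\chi^2\big(2\mathsf a^0_\gamma\mathsf a'_\gamma+\mathsf a_\gamma'^2\big)\mathsf H_\gamma.
\end{equation}
The first equality defines $\mathsf R$.

\step{3}{the map} Let $\tilde{\mathsf N}=\mathsf N-\langle\mathsf N\rangle$. Define $\mathcal F(X)$ by
\begin{gather*}
(b',\pi')_{\gamma,j}\mapsto\vartheta\,\mathcal S_jF_{\gamma,j},\qquad\mathsf a'_\pm\mapsto\frac{((\mathsf H_+,\mathsf H_-)^{-1}\mathsf R)_\pm-\mathsf a_\pm'^2}{2\mathsf a^0_\pm},\qquad c\mapsto c-\mathsf B^{-1}([E_i])_i,\\
\tilde u\mapsto\tilde u-\partial_\phi^{-1}\tilde{\mathsf N}_\theta,\qquad\tilde\psi\mapsto\tilde\psi-r\lambda^{-1}\partial_\phi^{-2}\tilde{\mathsf N}_z,\qquad\tilde p\mapsto\tilde p-\lambda^{-1}\partial_\phi^{-1}\tilde{\mathsf N}_r.
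\end{gather*}
These formulas do not depend on the units. The map $\mathcal F$ is a polynomial of degree two, is local in $(\eta,\ell)$, and preserves the class of unknowns of Step 1. It loses at most three derivatives.

At a fixed $(\eta,\ell)$, let $\|X\|_m$ be the largest of the three quantities
\begin{gather*}
\ep^{-0.7}\sup\frac{|\mathsf a'_\gamma|_m}{\sqrt{\zeta_*}},\qquad\ep^{-0.8}\sup_\gamma\sum_je^{|j|}\sup\frac{j^2|b'_{\gamma,j}|_m+|j|k|\pi'_{\gamma,j}|_m}{\sqrt{\zeta_*}\,\cP},\\
\ep^{-0.95}\Big(|c|_m+\sup\frac{|\tilde u|_m+|\tilde\psi|_m+|\tilde p|_m}{\zeta_*}\Big).
\end{gather*}
The suprema are taken over $Y$, $\phi$ and the labels.

\step{4}{contraction} We claim that for $3\le m\le\Lambda$ and $\|X\|_m,\|X'\|_m\le2$,
\begin{equation}\label{e.contr}
\|\mathcal F(X)\|_{m-3}\le1,\qquad\|\mathcal F(X)-\mathcal F(X')\|_{m-3}\le\tfrac12\|X-X'\|_m.
\end{equation}
By \eqref{e.fast}, $\partial_r$ costs $\lambda\Lambda^C$ and $\partial_z$ costs $\ep\Lambda^C$. The operators $\partial_\phi$, $\partial_\phi^{-1}$ and $\mathcal S_j$ cost $\Lambda^C$. We choose $\delta$ so small that all powers of $\Lambda$ which occur are at most $\lambda^{1/2}$. No term contains more than five factors $\lambda$, so the total loss in any term is at most $\ep^{-0.01}$. Up to such losses, $b$ has size $\ep^{1/2}\sqrt{\zeta_*}\cP$ in the weighted sum over $j$, $u'$ has size $\ep^{0.95}\zeta_*$, and $\sum a\otimes a$ has size $\ep\zeta_*$.

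\emph{Waves.} Recall that $k\simeq\ep^{-1/2}$. By \eqref{e.phase}, each of (F1), (F2) and (F4) gains $\ep^{1/2}$ over $b$, and (F3) gains $\ep^{0.45}$. Each term has at most one net factor of $j$ or $j''$. Since $\cP^2\le\cP$ and $e^{|j|}$ is submultiplicative,
$$\sum_je^{|j|}\sup\big(|F_j|_{m-3}/\sqrt{\zeta_*}\cP\big)\le\ep^{0.94}.$$
By Lemma \ref{l.pulse}(i), the new $(b',\pi')$ has norm at most $\ep^{0.1}$.

\emph{Pulse strengths.} The largest terms of $\mathsf R$ are the products of $b'$ with the principal pulse, which have size $\ep^{1.3}\zeta_*$. Those containing $a-b$ have size $\ep^{1.5}\zeta_*$. All others have size $\ep^{1.9}\zeta_*$, because $\partial_t$ and $\partial_z$ gain $\ep$ on functions independent of $\phi$. So the new $\mathsf a'$ is at most $\ep^{0.79}\sqrt{\zeta_*}$, and its norm is at most $\ep^{0.09}$.

\emph{Mean corrections.} We have $([E_i])_i=\mathsf Bc+O(\ep^{0.99})$. By \eqref{e.fast},
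\begin{align*}
\tilde{\mathsf N}_\theta&=\partial_\phi\tilde u+O(\ep^{0.99}\zeta_*),\\
\tilde{\mathsf N}_z&=r^{-1}(\lambda\partial_\phi^2+\mathcal X_r\partial_\phi)\tilde\psi+O(\ep^{0.99}\zeta_*),\\
\tilde{\mathsf N}_r&=(\lambda\partial_\phi+\mathcal X_r)\tilde p-2\Omega\tilde u+O(\ep^{0.99}\zeta_*).
\end{align*}
Indeed, every other term linear in $(u',\tilde p)$ contains $U_r$, $\partial_z$, $\ep\mathcal X_t$ or the viscosity, and the remaining terms are quadratic. The leading terms cancel in the definition of $\mathcal F$. So the new $(c,\tilde u,\tilde\psi,\tilde p)$ has norm at most $\ep^{0.03}+\Lambda^C/\lambda$.

Every constant, linear and bilinear term of $\mathcal F$ has thus been bounded by a positive power of $\ep$ on the ball. This proves \eqref{e.contr} for small $h_0$.

\step{5}{the approximate fixed point} Put $X^{(0)}=0$ and $X^{(i+1)}=\mathcal F(X^{(i)})$. These are smooth and globally defined. By \eqref{e.contr}, for $3i+3\le\Lambda$,
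$$\|X^{(i)}\|_{\lfloor\Lambda\rfloor-3i}\le1,\qquad\|X^{(i+1)}-X^{(i)}\|_{\lfloor\Lambda\rfloor-3i-3}\le2^{-i}.$$
Let $(\chi_n(\ell))$ be a partition of unity subordinate to the intervals $|\ell-n|<1$. Set $X=\sum_n\chi_nX^{(i_n)}$, where $i_n=\lfloor\Lambda(n)/10\rfloor$. Near each point, $X$ differs by at most $C2^{-\Lambda/11}$ from one iterate of index at least $\Lambda/11$. Therefore
$$\|X\|_m\le2,\qquad\|\mathcal F(X)-X\|_m\le e^{-c\Lambda},\qquad m=\lfloor\Lambda/2\rfloor.$$

For this $X$, every part of $\NS(u,p)$ is $O(e^{-c\Lambda})$ in jets of order $m-3$.
\begin{itemize}
\item For $\tilde{\mathsf N}$ and $[E_i]$ this follows from the definition of $\mathcal F$.
\item For $V$ it follows from \eqref{e.V}. Then \eqref{e.mean} gives it for $\langle\mathsf N\rangle$, since $T-T_*=O(e^{-\Lambda})$.
\item For the waves, $\mathcal L_j(b_j,\pi_j)-F_j$ consists of $\mathcal L_j$ applied to $X-\mathcal F(X)$, and of terms containing $\vartheta'$ or $1-\vartheta$. The latter are supported where $\cP\le e^{-c\Lambda^2}$. The bound holds after summing over $j$ with the weight $e^{|j|}$.
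\end{itemize}

Outside $(Y_1,Y_2)$ we have $\zeta_*=e^{-\Lambda}$, so all corrections are $O(e^{-c\Lambda})$ there. Multiply their vector potentials, $\tilde u$ and the pressure corrections by a cut-off in $Y$ which is supported in $(Y_0,Y_3)$ and equals $1$ on $[Y_1,Y_2]$. This preserves the bound, and $(u,p)=(U,P)$ outside $\mathcal A$.

Now substitute the physical value of $\phi$, and put $f=\NS(u,p)$. Each physical derivative costs at most $|j|M^C$ in local units, and $|j|^n\le n!\,e^{|j|}$. Since $\Lambda=M^{2\delta}$, this gives (b). The corrections are at most $\ep^{0.4}$ in local units, so (a) follows from Proposition \ref{p.back}(i). Property (c) holds by construction.\qed

\section{Proof of the main results}\label{s.proof}

Let $d=|x|+\sqrt\tau$. We have $|z|\le M_*(q)\sqrt q$ and $q\le\tau+z^2$, and the function $M_*(s)\sqrt s$ is increasing. Hence
\begin{equation}\label{e.dq}
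c\sqrt{q+y}\le d\le CM_*(q+y)\sqrt{q+y}.
\end{equation}

\subsection{Proof of Theorem \ref{t.log}}

Take $M=(\ell_0^2+\ell^2)^{1/\delta}$, which is $h_0$-admissible for large $\ell_0$. Let $(u,p,f)$ be given by Theorem \ref{t.general}. Since $e^{-M^\delta}\le e^{-\ell^2}$, part (b) shows that every derivative of $f$ is $O(q^n)$ for all $n$ as $q\to0$. So $f$ extends smoothly to the origin. By (a) and \eqref{e.dq},
$$|u|\le CM_*(q+y)^2/d\le C\log^{4/\delta}(2+1/d)/d\qquad\text{for }d\le2.$$

Let $\chi(x,t)$ be an axisymmetric cut-off, equal to $1$ near the origin and supported in $\{|x|<1,\ t>-\frac12\}$. Replace $u$ by $\curl(\chi\mathbf A)+\chi u^\circ e_\theta$ and $p$ by $\chi p$. The new force coincides with $f$ near the origin, and it is smooth elsewhere up to $t=0$. We extend it to a smooth compactly supported function and shift the time by $1$. This gives \eqref{e.main} with $\beta=4/\delta$.

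By (a), $|u|\ge c/r$ on the set $\{C\sqrt\tau\le r\le c,\ |z|\le cr\}$. So the origin is singular, and the lower bound in \eqref{e.L3} holds. The upper bound in \eqref{e.L3}, the bound in $L^\infty_tL^2_x$ and \eqref{e.orlicz} follow by integrating \eqref{e.main}. For \eqref{e.orlicz} we use that $s^3/\log^{3\beta+2}(e+s)$ is comparable to an increasing function. The energy identity for $t<1$ gives $\nabla u\in L^2_{t,x}$.\qed

\subsection{Proof of Theorem \ref{t.typeI}}

Take $M\ge1/h_0$ constant. By Theorem \ref{t.general} and \eqref{e.dq}, we have $|u|\le CM^2/d$ and $|f|\le CM^3e^{-M^\delta}/d^3$. The origin is singular by part (a). It remains to set $N=CM^2$ and $c=\delta/3$.\qed

\appendix
\section{Auxiliary results}\label{s.app}

We begin with the exact solution near the axis. Given a polynomial $P_0(\eta)$ and $\beta_0\in(0,1)$, put
$$\chi=\frac{\eta^2}{\eta^2+\beta_0^2},\qquad H=\eta(\tfrac52-2\eta^2),\qquad\Theta=\int_0^\eta\frac{2\chi}H\ge0,$$
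$$\mathsf c=\sD_{-1/2}(2\eta)+2\eta\,\sZ_{-1/2}(2\eta)+\sZ_{-1}P_0.$$
Note that $\mathsf c(0)=P_0'(0)$. Let $\mathcal J(x)=\sum_k\frac{(-x)^k}{k!(k+1)!}=J_1(2\sqrt x)/\sqrt x$, where $J_0,J_1$ denote Bessel functions. It is positive on $[0,3]$.

\begin{lemma}\label{l.core}
Let $A$ be large, and let $\omega$ and $h_0$ be small depending on $A$. There is an exact smooth axisymmetric solution of \eqref{e.ns} with $f=0$ in the region $X:=AY\le3$. Its profiles are regular and satisfy, in $C^3$ with respect to $(X,\eta,\ell)$,
$$\Omega=\omega e^{-A\Theta}\varphi,\qquad\varphi=\mathcal J(\chi X)+O(1/A),\qquad W=2\eta+\frac{\mathsf cX}{2A}+O(A^{-2}).$$
As $h_0\to0$ they converge, with all derivatives, to a solution of the limit system with $T=0$ and $P(0,\eta)=P_0$.
\end{lemma}

\begin{proof}
Put $\mathsf u=U_r/r=-\frac1{2y}\int_0^yw_z$, $D_t=\partial_t+2y\mathsf u\partial_y+w\partial_z$ and $\tilde P=P+w_z$. The equations are
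\begin{gather*}
(2y\partial_y^2+4\partial_y)\Omega=D_t\Omega+2\mathsf u\Omega-\Omega_{zz},\qquad(2y\partial_y^2+2\partial_y)w=D_tw+\tilde P_z-2w_{zz},\\
\tilde P_y=\Omega^2-D_t\mathsf u-\mathsf u^2+\mathsf u_{zz}.
\end{gather*}
Write $W=2\eta+\hat W/A$. On the axis prescribe $\varphi=1$, $\hat W=0$ and $\tilde P=P_0$. Let $\mathcal K_iX^k=X^{k+1}/((k+1)(k+i))$. Using \eqref{e.der} and $H\Theta'=2\chi$, the system becomes
\begin{equation}\label{e.corefix}
(1+\chi\mathcal K_2)\varphi=1+A^{-1}\mathcal K_2\mathcal N_1,\qquad\hat W=\tfrac12\mathsf cX+A^{-1}\mathcal K_1\mathcal N_2.
\end{equation}
Here $\mathcal N_1,\mathcal N_2$ are quadratic expressions in $(\varphi,\hat W)$. They are built from $\partial_\eta$, $\partial_\ell$, $X\partial_X$, integration and averaging over $[0,X]$. Their coefficients are analytic in $(\eta,\ell)$, independent of $X$, and bounded uniformly in $A$ once $\omega$ and $h_0$ are small.

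For $F=\sum f_k(\eta,\ell)X^k$ and a small fixed $\rho_0$, define
$$\|F\|_j=\sum_{k,n\ge0}\frac{4^k\rho_0^n}{(2k+n+2)^j}\,\frac{(2k)!}{(2k+n)!}\max_{|\alpha|=n}\sup|\partial^\alpha f_k|.$$
The Leibniz rule and the inequality $\binom{2k}{2k_1}\binom n{n_1}\le\binom{2k+n}{2k_1+n_1}$ give $\|FF'\|_{i+j}\le\|F\|_i\|F'\|_j$ for $i,j\ge0$. Say that a term has order $j$ if it is bounded in $\|\cdot\|_j$. Comparing weights, we see that each of the three derivatives raises the order by one. Integration in $X$ lowers it by one. Any operator $X^k\mapsto O((k+1)^{-2})X^{k+1}$ lowers it by two.

The right-hand sides of the first two equations have order two, apart from $\tilde P_z$. Since $y\mathsf u_y=-\frac12w_z-\mathsf u$, the terms $\Omega^2$, $D_t\mathsf u$ and $\mathsf u^2$ have order at most two. They contribute order two to $\tilde P_z$. The term $\mathsf u_{zz}$ has order three. It is linear and contains an average, which supplies a second factor $(k+1)^{-1}$ when it is integrated. So it too contributes order two.

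Thus $\mathcal K_2\mathcal N_1$ and $\mathcal K_1\mathcal N_2$ are bounded and Lipschitz on bounded sets for $\|\cdot\|_0$. Also $\|(\chi\mathcal K_2)^n\|\le C^n/(n!)^2$, so $1+\chi\mathcal K_2$ is invertible, and $(1+\chi\mathcal K_2)^{-1}1=\mathcal J(\chi X)$. For large $A$, \eqref{e.corefix} is solved by contraction. The solution is Lipschitz in the coefficients, and $\|h\|_0+\|1/M\|_0\le Ch_0$ by Cauchy's estimates. Finally, a bound in $\|\cdot\|_0$ implies uniform analyticity on $X\le3$, since $\binom{2k+n}n\le(1.1)^{2k}11^n$.
\end{proof}

Next comes the helical exterior.

\begin{lemma}\label{l.ext}
Let $\Gamma_\infty>0$. There is an exact solution of \eqref{e.ns} with $f=0$ and $U_r=0$, smooth for $y>0$ and $\tau\ge0$, which is independent of $z$. It has primitives, also independent of $z$, for which $T=0$. For $y\ge\tau$ it satisfies $|U|\le CM_*(y)/r$ and $\Gamma\ge cM_*(y)$. Its profiles are regular on compact ranges of $Y>0$ and converge as $h_0\to0$. Up to relative corrections $O(1/Y)$, which persist under $Y\partial_Y$ and $\partial_\eta$, the limits are
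$$G=\Gamma_\infty,\quad\Psi=\frac{R\Gamma_\infty}{\sqrt2},\quad I=Y\Gamma_\infty,\quad J=\frac{R\Gamma_\infty^2}{\sqrt2},\quad P=-\frac{\Gamma_\infty^2}{4Y},$$
and $\Sigma=O(\Gamma_\infty^2/Y)$.
\end{lemma}

\begin{proof}
If $m'(\infty)=0$, an integration by parts in $v$ shows that $\mathcal H[m]=\int_0^\infty m(\tau+\frac y{2v})e^{-v}dv$ solves $\mathcal H_t=2y\mathcal H_{yy}$. Take $\Gamma=\mathcal H[m_1]$ and $\psi=\mathcal H[m_2]$, where $m_2(0)=0$ and
$$m_1(s)=\frac{\Gamma_\infty}{\sqrt\pi}\int_0^\infty M_*(s/v)\,v^{-1/2}e^{-v}dv,\qquad\sqrt s\,m_2'(s)=\frac{\Gamma_\infty}{\sqrt{2\pi}}\int_0^\infty M_*(s/v)\,e^{-v}dv.$$
Put $P=-\int_y^\infty\Omega^2$. This is an exact solution. At $\tau=0$ we have $rw=\int_0^\infty(\sqrt s\,m_2')(\frac y{2v})\,v^{-1/2}e^{-v}dv$. By Fubini's theorem, $rw=\Gamma/\sqrt2$ there, so that $w^2-y\Omega^2=0$.

At $\tau=0$ we may therefore set $\Sigma=0$, $I=\int_0^y\Gamma$ and $J=\int_0^yw\Gamma$. We extend these functions by
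$$I_t=2y\Gamma_y-2\Gamma,\qquad J_t=-\int_y^\infty\partial_t(w\Gamma),\qquad\Sigma_t=-\int_y^\infty\partial_t(w^2-y\Omega^2).$$
Then \eqref{e.prim} holds and \eqref{e.stress} vanishes. The functions $m_1,m_2$ are holomorphic in a sector, and $M_*(s')/M_*(s)$ lies between $(s'/s)^{\pm h_0}$. Differentiation under the integrals now gives the bounds, the Gevrey estimates and the convergence. For constant $M$ the stated limits are the values at $\tau=0$, and the corrections are $O(\tau/y)$.
\end{proof}

The next statement is the fundamental lemma of convex integration \cite[Section 2.4]{Gromov}. See \cite{DMN} for this parametric and relative form.

\begin{lemma}\label{l.gromov}
Let $D$ be a compact rectangle, $\mathcal O\subset D\times\R^2$ open, and $g:D\to\R^2$ smooth. Suppose that $\mathcal O$ has a continuous section which equals $g$ near a closed set $D_0$. Suppose also that each $g(x)$ lies in the convex hull of the component of $\mathcal O_x$ containing that section. Then there is a smooth family of loops in $\mathcal O_x$ with mean $g(x)$, which are constant for $x$ near $D_0$.
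\end{lemma}

We end with the estimate used at the edges of the stress. The notation is that of Section \ref{s.waves}.

\begin{lemma}\label{l.markov}
Let $F$ be regular on $\mathcal A$, with $|F|\le C\zeta_*$. If $C_*$ is large, the nonconstant part of the $m$-jet of $F$ has norm at most $\zeta_*/\Lambda$ for all $m\le2\Lambda$.
\end{lemma}

\begin{proof}
Where $\zeta\ge e^{-2\Lambda}$ we have $|(\log\zeta)'|\le C\Lambda^2$. So $\zeta_*$ varies by a bounded factor on cubes of side $\Lambda^{-2}$. Take a cube in $\mathcal A$ of side $\rho_1=\Lambda^{-C_1}$ containing the base point. For large $C_1$, the Taylor polynomial of $F$ of degree $D=\lceil2\Lambda\rceil$ differs from $F$ on this cube by at most $e^{-2\Lambda}$. It is therefore bounded there by $C\zeta_*$. Markov's inequality for polynomials gives $|\partial^\alpha F|\le C(2D^2/\rho_1)^{|\alpha|}\zeta_*$ at the base point, for $|\alpha|\le D$. It suffices to take $C_*\ge C_1+4$.
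\end{proof}

\end{document}
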